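\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title[Littlewood--Richardson coefficients and Coulomb gases]
{Littlewood--Richardson coefficients \\ in large rank and Coulomb gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\A}{{\mathfrak{A}}}
\newcommand{\Hi}{{\mathcal{H}}}
\newcommand{\Rr}{{\mathcal{R}}}
\newcommand{\Uu}{{\mathcal{U}}}
\newcommand{\D}{{\mathcal{D}}}
\newcommand{\Er}{{\mathcal{E}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Var}{Var}
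\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
We find the asymptotics of individual Littlewood--Richardson coefficients of
$U(N)$, with relative error tending to zero, when $N\to\infty$ and the highest
weights are of order $N$. The two factors may have arbitrary analytic, one-cut,
unsaturated limit shapes, and the formula holds for irreducible components which
carry all but a vanishing fraction of the dimension of the tensor product. It
says that a random component is distributed like an explicit discrete Coulomb
gas reweighted by a Gaussian factor. The proof rests on a spectral gap and an
integration by parts for a pair of random matrices with non-commutative entries.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Need for asymptotics of individual multiplicities}

Let $V_\lambda$ be the irreducible representation of $U(N)$ with the highest
weight, or \emph{signature}, $\lambda=(\lambda_1\geq\dots\geq\lambda_N)$. We write
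$\dim\lambda$ for its dimension and $c^\nu_{\lambda\mu}$ for the multiplicity of
$V_\nu$ in $V_\lambda\otimes V_\mu$. The Littlewood--Richardson rule expresses
this multiplicity as a number of tableaux, but gives little idea of its size.
The probabilistic approach is to study the measure
\[
P_{\lambda\mu}(\nu)=\frac{c^\nu_{\lambda\mu}\,\dim\nu}{\dim\lambda\,\dim\mu}.
\]
For fixed $N$ and large weights it is approximated by the law of the eigenvalues
of a sum of two independent invariant random matrices, by the work of Heckman
\cite{Hec} and of Collins and \'Sniady \cite{CS}.

We consider the limit in which $N\to\infty$ and the entries of $\lambda$ and
$\mu$ are of order $N$. The lattice spacing is then comparable with the spacing
of the eigenvalues, and this approximation fails. Moreover, $P_{\lambda\mu}$ lives
in a space of growing dimension, so a limit theorem for a few statistics of
$\nu$ does not determine any single multiplicity. Our aim is to determine the
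multiplicities themselves.

\subsection{Tensor products for the series of unitary groups}

The link between this problem and free probability is due to Biane \cite{Bia}.
In our scaling, Bufetov and Gorin proved the law of large numbers \cite{BG1} and
the central limit theorem \cite{BG2} for $P_{\lambda\mu}$. Collins, Novak and
\'Sniady \cite{CNS} explained the former by the asymptotic freeness of matrices
with non-commutative entries. Ahn \cite{Ahn} found the fluctuations of the
longest rows for products of sufficiently many factors.

The size of the multiplicities has been studied on exponential scales.
Belinschi, Guionnet and Huang \cite{BGH} obtained a large deviation upper bound
at speed $N^2$. Narayanan and Sheffield \cite{NS} proved a large deviation
principle for sums of random matrices. Pak, Panova and Yeliussizov \cite{PPY}
determined the largest coefficient with $n$ boxes up to a factor
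$e^{O(\sqrt n)}$.

\subsection{The main result: Multiplicities and Coulomb gases}

Put $x_i=(\nu_i-i+\frac12)/N$. We prove in Theorem \ref{theo:main} that for a
$P_{\lambda\mu}$-typical $\nu$
\[
c^\nu_{\lambda\mu}=\big(1+o(1)\big)\,C_N\,\dim\lambda\,\dim\mu\,\dim\nu\;
e^{-N\sum_iV(x_i)}\;e^{-\frac12\langle X,(\Sigma^{-1}-1)X\rangle}.
\]
Here $X$ is the sequence of centered Chebyshev statistics of $x_1,\dots,x_N$. The
potential $V$ and the matrix $\Sigma$ are given explicitly by free convolution,
and $C_N$ is given by a Hankel determinant. It follows that $P_{\lambda\mu}$ has
the same asymptotically negligible events as an orthogonal polynomial ensemble
conditioned on the number of boxes (Corollary \ref{coro:contiguity}).

The limit shapes of $\lambda$ and $\mu$ are assumed to be analytic, supported on
one interval and of density less than one. We do not treat other shapes, nor
atypical $\nu$.

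\subsection{The main tool: integration by parts with non-commutative entries}

As in \cite{Bia,CS,CNS}, we attach to $V_\lambda$ and $V_\mu$ two matrices $A$
and $B$ with non-commutative entries. We show that the commutators with $A$ and
$B$ have a spectral gap, uniformly in $N$, on matrices whose entries have small
degree. The argument is modelled on the one of Murray and von Neumann for free
groups \cite{MvN}. The gap allows an integration by parts in the spirit of
Malliavin calculus. From it we deduce that $P_{\lambda\mu}$ depends, in total
variation, only on the smooth linear statistics of $\mu$.

We may therefore replace $V_\mu$ by $V_{\mu'}\otimes(\C^N)^{\otimes m}$, where $m$
is a small multiple of $N^2$. The factor $(\C^N)^{\otimes m}$ has the same
smoothing property, so we may then replace $P_{\lambda\mu'}$ by a Coulomb gas.
Finally, tensoring with $\C^N$ nearly maps Coulomb gases to Coulomb gases. The
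idea of extracting a small Gaussian-like component comes from the theory of
Wigner matrices \cite{EPRSY}.

\subsection{Overview of this article}

Section \ref{sec:prelim} fixes the notation from representation theory, and
Section \ref{sec:shapes} defines the limit objects. Section \ref{sec:main}
contains the main theorem, its proof, and then the lemmas on which the proof
relies. Section \ref{sec:applications} gives consequences and an example.

\section{Preliminaries of representation theory}
\label{sec:prelim}

Constants $C,c>0$ do not depend on $N$, which is always assumed to be large.
For non-real $z$ we put $\eta=\min(1,|\im z|)$. We write $O_\eta(u)$ for a
quantity bounded by $C\eta^{-C}u$, uniformly for $z$ in bounded sets. The Cauchy
transform of a measure $\rho$ is $G_\rho(z)=\int(z-x)^{-1}d\rho(x)$.

\subsection{Signatures and boxes}

A signature $\kappa$ has the \emph{size} $|\kappa|=\sum\kappa_i$ and the
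\emph{positions} $x_i=(\kappa_i-i+\frac12)/N$. Adding a box moves one position
from $b-\frac1{2N}$ to $b+\frac1{2N}$ for some $b\in\frac1N\Z$, and we identify
the box with $b$. This raises the \emph{height function}
$h_\kappa(b)=\#\{i:x_i>b\}$ by one at a single point of $\frac1N\Z$. The
transition and co-transition measures
\[
p_\kappa(b)=\frac{\dim(\kappa+b)}{N\dim\kappa},\qquad
q_\kappa(b)=\frac{\dim(\kappa-b)}{N\dim\kappa}
\]
are probability measures on the addable and the removable boxes. By Weyl's
dimension formula,
\begin{gather*}
\Pi_\kappa(z):=\prod_i\frac{z-x_i+\frac1{2N}}{z-x_i-\frac1{2N}}
=1+G_{p_\kappa}(z),\qquad \Pi_\kappa^{-1}=1-G_{q_\kappa}.
\end{gather*}
In particular $|\Pi_\kappa|^{\pm1}\leq 2/\eta$, and
\begin{equation}
\label{eq:Pi}
\log\Pi_\kappa=\frac1N\sum_i\frac1{z-x_i}+O_\eta(N^{-2}),\qquad
\frac{\Pi_{\kappa+b}}{\Pi_\kappa}=\frac{(z-b)^2}{(z-b)^2-N^{-2}}.
\end{equation}
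The same formula gives, for distinct addable boxes $b_1,\dots,b_k$,
\begin{equation}
\label{eq:weights}
p_\kappa(b_i)\geq N^{-2},\qquad
\frac{\dim(\kappa+b_1+\dots+b_k)}{N^k\dim\kappa}\geq\prod_ip_\kappa(b_i).
\end{equation}

We denote by $U$ the Markov kernel which adds a box with the law $p_\kappa$. It
acts on measures from the right and corresponds to tensoring with $\C^N$. The
$\ell^1$ norm of a measure on signatures is $\|\cdot\|_1$.

\subsection{Random matrices with non-commutative entries}

Let $\A=\End(V_\lambda\otimes V_\mu)$ and $\Hi=M_N(\C)\otimes\A$. On any matrix
algebra $\tau$ denotes the normalized trace, $\|Y\|_2^2=\tau(Y^*Y)$, and $\|Y\|$
is the operator norm. Let $\tr:\Hi\to\A\subset\Hi$ be the normalized partial
trace, and let $Y^T$ be the matrix with the entries $(Y^T)_{ij}=Y_{ji}\in\A$.

Let $E_{ij}$ be the matrix units and $e_{ij}\in\A$ their action on $V_\lambda$.
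The Perelomov--Popov matrix \cite{PP} is
\[
A=\frac1N\sum_{i,j}E_{ij}\otimes e_{ji},
\]
and $B$ is defined likewise from $V_\mu$. The matrix $A$ acts by the scalar $b$ on
$V_{\lambda+b}\subset\C^N\otimes V_\lambda$, so $\tr f(A)=\int f\,dp_\lambda$. The
matrix $A^T-1$ is also self-adjoint, and its eigenvalues are the removable boxes.

Put $\partial_{ij}=[e_{ij},\cdot\,]$. If $Y$ commutes with the action of $U(N)$ on
$\C^N\otimes V_\lambda$, then $\partial_{ij}Y=[Y,E_{ij}]$, and reordering the
entries gives
\begin{equation}
\label{eq:transpose}
(YA)^T=(A^T-1)Y^T+\tr Y.
\end{equation}
The same holds for $A+B$ and the action on $\C^N\otimes V_\lambda\otimes V_\mu$.

The \emph{degree} of an irreducible representation whose signature has size zero
is the sum of the positive entries of that signature. In degree $d$ the Casimir
operator $\sum\partial_{ij}^*\partial_{ij}$ equals $2Nd+O(d^2)$, and it is at least
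$2N$ if $d\geq1$. Each of the two tensor factors gives an action of $U(N)$ on $\A$
by conjugation. Let $\A_d$ be the sum of the components of degree at most $d$ for
both actions, and let $\Hi_d=M_N(\C)\otimes\A_d$. The entries of $f(A)$ span a
representation of degree at most one. Hence multiplication by $f(A)$ changes the
degree by at most one.

\subsection{Harmonic functions}

A function $F$ on the signatures of size at most $n$ is \emph{harmonic} if
$F(\kappa)=\sum_bp_\kappa(b)F(\kappa+b)$ whenever $|\kappa|<n$. It is determined
by its values in size $n$, which are arbitrary.

A function on signatures acts on a representation by a scalar on each isotypic
component. For $S\subset\{1,\dots,k\}$ let $F_S$ be the operator on
$(\C^N)^{\otimes k}\otimes V_\kappa$ given by the action of $F$ on
$(\C^N)^{\otimes S}\otimes V_\kappa$. We define the $k$-th derivative
\[
D_kF(\kappa)=\sum_S(-1)^{k-|S|}F_S.
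\]
If $F$ is harmonic and $j\in S$, the partial trace of $F_S$ over the $j$-th factor
is $F_{S\setminus\{j\}}$. In this case $D_kF(\kappa)$ is the orthogonal projection
of $F_{\{1,\dots,k\}}$ onto the operators all of whose $k$ partial traces vanish.

\section{Limit shapes}
\label{sec:shapes}

\subsection{Regular shapes}

We call a probability measure \emph{one-cut} if its density is
$g(x)\sqrt{(x-\alpha)(\beta-x)}$ on $[\alpha,\beta]$, where $g$ is positive and
real-analytic on this closed interval. Put $r=(\beta-\alpha)/4$ and parametrize the
complement of the support by
\[
z=\tfrac12(\alpha+\beta)+r(\zeta+\zeta^{-1}),\qquad|\zeta|>1.
\]
The condition means that the Cauchy transform $G$ continues holomorphically
across $|\zeta|=1$ and that $\im G/\im\zeta$ is negative on this circle, including
its limits at $\pm1$.

A \emph{regular shape} is a one-cut measure $\rho$ with density less than $1$. We
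attach to it a function $y$ and a measure $\sigma$ by
\[
y=e^{G_\rho}=1+G_\sigma.
\]
The density of $\sigma$ is $|y|\sin(\pi\rho)/\pi$, so $\sigma$ is one-cut.
Conversely, every one-cut $\sigma$ with $1+G_\sigma(\alpha)>0$ comes from a regular
shape, whose density is $-\arg y(x+i0)/\pi$.

Adding $sN^2$ random boxes will change $\rho$ into the shape $\rho_s$ defined by
\begin{equation}
\label{eq:flow}
y_s\big(z+sy(z)\big)=y(z).
\end{equation}
This defines a regular shape for all small $s$ \emph{of either sign}. Indeed,
$z+sy$, as a function of $\zeta$, has two simple real critical points near $\pm1$.
Let $\alpha_s,\beta_s$ be the critical values. Then
$\sqrt{(z+sy-\alpha_s)(z+sy-\beta_s)}$ is holomorphic in $\zeta$. Hence the
parameter $\zeta_s$ of the point $z+sy$ relative to $[\alpha_s,\beta_s]$ is a
holomorphic perturbation of $\zeta$ on a neighborhood of $\{|\zeta|\geq1\}$. The
conditions above are open, and everything depends analytically on $s$. From
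\eqref{eq:flow} we get
\begin{equation}
\label{eq:burgers}
\partial_s\log y_s=-\partial_zy_s,\qquad
\partial_s\int f\,d\rho_s=\int f'\,d\sigma_s.
\end{equation}

\subsection{Signatures with a specified shape}

The fluctuation of a signature $\kappa$ around $\rho$ and its norms are
\[
X_\kappa(f)=\sum_if(x_i)-N\int f\,d\rho,\qquad
\|X_\kappa\|_{(\ell)}=\sup_{\|f\|_{C^\ell(\R)}\leq1}|X_\kappa(f)|.
\]
Its \emph{modes} are $X_k=X_\kappa(f_k)$, $k\geq1$, where
$f_k=(\zeta^k+\zeta^{-k})/\sqrt k$ is a polynomial in $z$. We use three notions of
approximation for a sequence $\kappa=\kappa^{(N)}$.

\begin{itemize}
\item It \emph{follows} $\rho$ if $\|X_\kappa\|_{(\ell)}=O(N^{-c})$ for some
$\ell$ and some $c>0$.
\item It is \emph{$c$-close} to $\rho$, where $0<c<\frac12$, if all positions lie
within $N^{-c}$ of $[\alpha,\beta]$ and
$|h_\kappa(b)-N\rho([b,\infty))|\leq N^{1-c}$ for all $b$.
\item A random $\kappa$ \emph{tracks} $\rho$ with amplitude $\theta\leq1$ (by
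default $\theta=1$) if, for some $c>0$,
\[
\E|\Pi_\kappa-y|^2=O_\eta(\theta^2N^{-2}),\qquad
\E\,\Pi_\kappa-y=O_\eta(N^{-1-c}).
\]
\end{itemize}
By \eqref{eq:Pi}, a sequence which follows $\rho$ satisfies
$\Pi_\kappa-y=O_\eta(N^{-1-c})$, uniformly in all non-real $z$.

\begin{example}
\label{ex:rounding}
Every regular shape is followed by its rounded quantiles. Define $t_i$ by
$\rho([t_i,\infty))=(i-\frac12)/N$, and let $\kappa_i$ be the integer nearest to
$Nt_i+i-\frac12$. The midpoint rule gives
$\sum f(t_i)-N\int f\,d\rho=O(N^{-2/3})\|f\|_{C^2}$. The second derivative of the
quantile function has finitely many zeros, each of finite order. By the
Erd\H{o}s--Tur\'an inequality and van der Corput's second derivative test, the
partial sums of the rounding errors are therefore $O(N^{1-c})$. Summation by parts
gives $\|X_\kappa\|_{(2)}=O(N^{-c})$. One exponent $c$ serves for all $\rho_s$ with
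small $s$, since the orders of the zeros stay bounded.
\end{example}

The second part of the next lemma is a form of an argument of Haagerup and
Thorbj\o rnsen \cite{HT}.

\begin{lemma}
\label{lem:HS}
\begin{enumerate}
\item If $\kappa$ is $c$-close to $\rho$, then $p_\kappa\to\sigma$. There is
$\eps_0>0$, depending on $c$, such that $p_\kappa(I)\geq C^{-1}|I|^{3/2}$ for all
intervals $I\subset[\alpha,\beta]$ with $|I|\geq N^{-\eps_0}$.
\item If $\kappa$ tracks $\rho$ with amplitude $\theta$, then for some $c$ and
$\ell$ it is $c$-close to $\rho$ with probability $1-o(1)$, and
\[
\E\big[\|X_\kappa\|_{(\ell)}^2;\ \kappa\text{ is $c$-close}\big]\leq
C\theta^2+o(1).
\]
For $f$ supported in a fixed interval, $\E X_\kappa(f)^2\leq C\|f\|_{C^\ell}^2$ and
$|\E X_\kappa(f)|\leq CN^{-c}\|f\|_{C^\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Helffer--Sj\"ostrand formula expresses the integral of such an $f$ against a
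signed measure as the planar integral of its Cauchy transform against a compactly
supported function bounded by $C\|f\|_{C^\ell}\eta^{\ell-1}$. For large $\ell$ this
absorbs the factors $\eta^{-C}$.

In (1), integration by parts gives $\Pi_\kappa-y=O_\eta(N^{-c})$, and we test
$p_\kappa-\sigma$ on a bump function. In (2), the Cauchy transform of $X_\kappa$ is
$N(\log\Pi_\kappa-\log y)+O_\eta(N^{-1})$. The difference of the logarithms is both
$O_\eta(|\Pi_\kappa-y|)$ and $(\Pi_\kappa-y)/y+O_\eta(|\Pi_\kappa-y|^2)$, which gives
all the moment bounds. Apply the bound on the mean to a cutoff of $[\alpha,\beta]$
on the scale $N^{-c'}$, with $c'$ small. It shows that the expected number of
positions at a larger distance tends to zero. Smoothing indicators on such a
scale gives the bound on the height function.
\end{proof}

\subsection{The Coulomb gas}

The functions
\[
\phi=y(\zeta)\,y(\zeta^{-1}),\qquad H=y(\zeta)+y(\zeta^{-1})=y+\phi/y,\qquad
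\tilde H=\frac{y-\phi/y}{\zeta-\zeta^{-1}}
\]
are holomorphic in $z$ near $[\alpha,\beta]$, where $\phi$ and $\tilde H$ do not
vanish. We define the potential $V$ by $V'=\log\phi$. On the support this reads
$V'(x)=2\,\mathrm{p.v.}\!\int(x-u)^{-1}d\rho(u)$. Fix a sufficiently small closed
interval $W$ containing $[\alpha,\beta]$ in its interior. The \emph{Coulomb gas} is
the probability measure
\begin{equation}
\label{eq:gas}
Q(\nu)=\frac1Z\,(\dim\nu)^2\,e^{-N\sum_iV(x_i)}
\end{equation}
on the signatures with all positions in $W$. Since $\dim\nu$ is proportional to
$\prod_{i<j}(x_i-x_j)$, this is an orthogonal polynomial ensemble, and $Z$ is an
explicit multiple of a Hankel determinant. We write $Q_s$ for the gas of $\rho_s$,
with the same $W$.

\subsection{The shape of a tensor product and its fluctuations}
\label{sec:convolution}

Let $\rho_1,\rho_2$ be regular shapes and let $\sigma=\sigma_1\boxplus\sigma_2$. The
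subordination functions $\omega_1,\omega_2$ satisfy
\[
G_\sigma=G_{\sigma_1}(\omega_1)=G_{\sigma_2}(\omega_2),\qquad
\omega_1+\omega_2=z+1/G_\sigma.
\]
We use the following result of Bao, Erd\H{o}s and Schnelli
\cite[Theorem 2.2 and Section 3.1]{BES}. The measure $\sigma$ is supported on one
interval $[\alpha,\beta]$, and its density is comparable with
$\sqrt{(x-\alpha)(\beta-x)}$. Each $\omega_i$ is continuous on the closed upper
half-plane and stays at a positive distance from the support of $\sigma_i$.

For points $z,z'$ with the parameters $\zeta,\zeta'$ we define
\begin{equation}
\label{eq:Sigma}
\begin{gathered}
\D(z,z')=\frac{(z-z')\big(1/G_\sigma(z)-1/G_\sigma(z')\big)}
{\big(\omega_1(z)-\omega_1(z')\big)\big(\omega_2(z)-\omega_2(z')\big)},\\
-\log\D=\sum_{k,l\geq1}\frac{\Sigma_{kl}}{\sqrt{kl}}\,\zeta^{-k}\zeta'^{-l}.
\end{gathered}
\end{equation}

\begin{lemma}
\label{lem:Sigma}
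The measure $\sigma$ comes from a regular shape $\rho$, and
$|\Sigma_{kl}-\delta_{kl}|\leq Ce^{-c(k+l)}$. For small $s$ the pair
$(\rho_1,\rho_{2,s})$ gives the shape $\rho_s$, and its matrix $\Sigma_s$ satisfies
$\Sigma_s-\Sigma\to0$ in the trace norm as $s\to0$.
\end{lemma}

\begin{proof}
Write $u_i(\omega)=1/G_{\sigma_i}(\omega)-\omega
=\mathrm{const}+\int(x-\omega)^{-1}d\hat\sigma_i(x)$, where $\hat\sigma_i$ is a
positive measure with the same support as $\sigma_i$. Then
\begin{equation}
\label{eq:subordination}
\omega_2=z+u_1(\omega_1),\qquad\omega_1=z+u_2(\omega_2),
\end{equation}
and consequently
\[
1-\D(z,z')=\prod_{i=1,2}\int
\frac{d\hat\sigma_i(x)}{(x-\omega_i(z))(x-\omega_i(z'))}.
\]
By \eqref{eq:Sigma}, $\D(z,\bar z)>0$ off the support. The Cauchy--Schwarz inequality
now shows that, for $|\zeta|,|\zeta'|\geq1$, the function $\D$ can vanish only if
both points lie on the boundary and $\omega_i(z')=\overline{\omega_i(z)}$. This means
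$\zeta\zeta'=1$.

Inside the support the Jacobian of \eqref{eq:subordination} is $\D(z,z)\neq0$, so
the $\omega_i$ continue analytically. Near an endpoint, $\omega_1$, $\omega_2$ and $z$
are holomorphic functions of $G_\sigma$. The square root behavior of the density
forces $z$ to have a simple critical point there. Hence $G_\sigma$ and the $\omega_i$
continue across $|\zeta|=1$, and $\sigma$ is one-cut. Also
$1+G_\sigma(\alpha)=y_1(\omega_1(\alpha))>0$, so $\rho$ exists.

We have $z-z'=r(\zeta-\zeta')(1-1/\zeta\zeta')$. At the boundary points
$\zeta'=\bar\zeta$, the other three differences in \eqref{eq:Sigma}, divided by
$\zeta-\zeta'$, are comparable with $|\im G_\sigma/\im\zeta|$ and so do not vanish.
Thus $\D/(1-1/\zeta\zeta')$ is holomorphic and zero-free near
$\{|\zeta|,|\zeta'|\geq1\}$. The coefficients of its logarithm decay exponentially,
which is the bound on $\Sigma$.

By \eqref{eq:flow}, the subordination functions of $(\sigma_1,\sigma_{2,s})$ at the
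point $z+sy$ are $\omega_1$ and $\omega_2+sy$, and the convolution is $\sigma_s$. By
the formula for $1-\D$, the functions $\D_s$, written in their own parameters,
converge to $\D$ uniformly on a fixed neighborhood of $\{|\zeta|,|\zeta'|\geq1\}$.
The last claim follows.
\end{proof}

Let $\lambda$ and $\mu$ follow $\rho_1$ and $\rho_2$. The central limit theorem of
Bufetov and Gorin for tensor products \cite{BG2} states that under $P_{\lambda\mu}$
the variables $X_k-\E X_k$ converge in moments to a centered Gaussian sequence with
the covariance $\Sigma$. (Their contour integral becomes \eqref{eq:Sigma} when the
integration variable is taken to be $G_\sigma(z)$.) Since $|\nu|$ is deterministic,
the first row and column of $\Sigma$ vanish. From now on we regard $\Sigma$ as a
matrix indexed by $k,l\geq2$.

\section{Tensor products and Coulomb gases}
\label{sec:main}

\subsection{The main result}

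\begin{theorem}
\label{theo:main}
Let $\lambda$ and $\mu$ follow regular shapes $\rho_1$ and $\rho_2$. Let $\rho$ and
$\Sigma$ be as in Section \ref{sec:convolution}, and let $r$, $V$, $Z$ and the modes
$X=(X_k)_{k\geq2}$ of $\nu$ be those attached to $\rho$. Then $\Sigma$ is invertible,
and
\[
c^\nu_{\lambda\mu}=\big(1+o(1)\big)\,\frac{\sqrt{2\pi}\,rN}{Z}\,
\dim\lambda\,\dim\mu\,\dim\nu\;e^{-N\sum_iV(x_i)}\;\Rr(X),
\]
where
\[
\Rr(X)=(\det\Sigma)^{-1/2}
\exp\big(-\tfrac12\langle X,(\Sigma^{-1}-1)X\rangle\big)
\]
and $o(1)$ tends to zero in probability when $\nu$ has the law $P_{\lambda\mu}$.
\end{theorem}

\begin{proof}
Invertibility is Lemma \ref{lem:invertible}. The identity
$\Sigma^{-1}-1=(1-\Sigma)+(1-\Sigma)\Sigma^{-1}(1-\Sigma)$ shows that the entries of
this matrix decay exponentially. Let $\gamma$ be the law of a sequence of
independent standard Gaussian variables. Then $\Rr$ is the density of the Gaussian
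law with the covariance $\Sigma$ with respect to $\gamma$.

Put $P=P_{\lambda\mu}$ and $n=|\lambda|+|\mu|$. Let $1_n$ be the indicator of
$\{|\nu|=n\}$, and let $\hat Q=\sqrt{2\pi}\,rN\,1_nQ$. Fix $\delta>0$ and a smooth,
compactly supported function $\Rr_\delta\geq0$ of finitely many of the modes
$X_2,X_3,\dots$ with $\int|\Rr-\Rr_\delta|\,d\gamma<\delta$. We shall prove that
\begin{equation}
\label{eq:goal}
\limsup_{N\to\infty}\|P-\Rr_\delta\hat Q\|_1=O(\delta),
\end{equation}
with an absolute implied constant. We choose a small $\eps>0$ depending on
$\Rr_\delta$, and then a small $t>0$. All norms below are estimated up to $o(1)$.

Firstly, we extract a power of $\C^N$. Let $\mu'$ be the rounded quantiles of
$\rho_{2,-t}$ from Example \ref{ex:rounding}. Put $P'=P_{\lambda\mu'}$ and
$m=|\mu|-|\mu'|=tN^2+O(N^{1-c})$. If $\tilde\mu$ is obtained from $\mu'$ by $m$ steps
of $U$, then $P'U^m=\E P_{\lambda\tilde\mu}$. By Lemma \ref{lem:growth}, $\tilde\mu$
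tracks $\rho_2$ with amplitude $\sqrt t$, with exponents and constants independent
of $t$. For a harmonic $\varphi$ with $|\varphi|\leq1$ on the sizes up to $n$, the
function $F(\kappa)=\sum_\nu P_{\lambda\kappa}(\nu)\varphi(\nu)$ is harmonic on the
sizes up to $|\mu|$. By Lemma \ref{lem:derivatives}(1), we may apply Lemma
\ref{lem:insensitive} to $F$. Together with Lemma \ref{lem:HS} this gives
\begin{equation}
\label{eq:step1}
\|P-P'U^m\|_1\leq C\sqrt t.
\end{equation}

Secondly, we match the fluctuations of $P'$ with those of a Coulomb gas. Let $\Uu$
be the kernel which applies $U$ until the size is $n$, and put
\[
J=\lfloor\eps rN\rfloor,\qquad s=-\frac{m-J}{N^2},\qquad
\tilde P=\frac1J\sum_{j=1}^JP'U^j.
\]
Then $\tilde P\,\Uu=P'U^m$. We center at $\rho_s$ and take the modes with respect to
the polynomials $f_k$ of $\rho_{-t}$. By the central limit theorem, Lemmas
\ref{lem:tensor} and \ref{lem:growth}, and \eqref{eq:burgers}, the modes under
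$\tilde P$ converge in law to $Y-uv$. Here $Y_1=0$, the sequence $(Y_k)_{k\geq2}$ is
centered Gaussian with the covariance $\Sigma_{-t}$, the variable $u$ is independent
and uniform on $[0,\eps]$, and $v_k=r\int f_k'\,d\sigma_{-t}$. We have $v_1\to1$ as
$t\to0$. The $v_k$ decay exponentially, uniformly in $t$, because $y_{-t}$ continues
across the unit circle.

Choose a smooth $\chi:\R\to[0,1]$, supported in $(-\eps,0)$, with
$\int\chi\geq(1-\delta)\eps$, and put
\[
\Phi=\sqrt{2\pi}\,\eps^{-1}\chi(X_1)\,\Rr_\delta.
\]
Let $\Phi_s$ be the value of $\Phi$ on the fluctuations around $\rho_s$ of the fixed
polynomials $f_k$ of $\rho$. By Lemma \ref{lem:Sigma} and the Cameron--Martin
formula, the law of $Y-uv$ is within $O(\delta)$ of $\Phi\gamma$ in total variation,
once $\eps$ and then $t$ are small. By Lemma \ref{lem:gas}, the same holds for the
limit law of the modes under $\Phi_sQ_s$.

Normalize the last measure, whose mass is $1+O(\delta)$. We can then couple it with
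$\tilde P$ so that, outside an event of probability $O(\delta)$, the difference of
each mode tends to zero in probability. Under both measures the signature is
$c$-close to $\rho_{-t}$ with probability $1-o(1)$, and $\|X\|_{(\ell)}$ is tight. On a
bounded interval the unit ball of $C^{\ell+1}$ is relatively compact in $C^\ell$.
Hence the difference of the fluctuations tends to zero in $\|\cdot\|_{(\ell+1)}$,
outside the same event. Lemmas \ref{lem:derivatives}(2) and \ref{lem:insensitive}
give
\begin{equation}
\label{eq:step2}
\|P'U^m-(\Phi_sQ_s)\Uu\|_1=O(\delta).
\end{equation}

Thirdly, we let the gas evolve. On the support of $\Phi_s$ the size is at most
$n-(m-J)$. Applying Lemma \ref{lem:evolution}(1) $m-J$ times, we get
\begin{equation}
\label{eq:step3}
\|(\Phi_sQ_s)\Uu-(\Phi_0Q)\Uu\|_1\leq C_\Phi t.
\end{equation}
We have $X_1=(|\nu|-n)/(rN)+o(1)$, so $Q(n-J\leq|\nu|\leq n)\leq\eps$ for large $N$.
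Sum the errors in Lemma \ref{lem:evolution}(2) over consecutive sizes and use the
Cauchy--Schwarz inequality. This gives, for $0\leq j\leq J$ and large $N$,
\begin{equation}
\label{eq:slices}
\big\|(\Rr_\delta1_{n-j}Q)U^j-\Rr_\delta1_nQ\big\|_1\leq C_\delta\sqrt\eps/N.
\end{equation}
The measure $(\Phi_0Q)\Uu$ is a combination of the measures
$(\Rr_\delta1_{n-j}Q)U^j$ with non-negative coefficients whose sum is
$\sqrt{2\pi}\,rN(1+O(\delta))$. Hence \eqref{eq:step1}--\eqref{eq:slices} bound the
left-hand side of \eqref{eq:goal} by
$O(\delta)+C_\delta\sqrt\eps+C\sqrt t+C_\Phi t$. This proves \eqref{eq:goal}.

Finally, \eqref{eq:goal} gives $\limsup\E_P|1-\Rr_\delta\hat Q/P|=O(\delta)$. On
$c$-close signatures $|X_k|\leq C_ae^{ak}\|X_\nu\|_{(\ell)}$ for every $a>0$. So under
$P$ the ratio $\Rr_\delta/\Rr$ converges in law to its value on the limiting Gaussian
sequence, and there $\E|1-\Rr_\delta/\Rr|<\delta$. As $\delta$ is arbitrary,
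$\Rr\hat Q/P\to1$ in probability. By \eqref{eq:gas} this is the stated formula.
\end{proof}

\subsection{Key lemmas: integration by parts}

In this subsection we assume only that the positions of $\lambda$ and $\mu$ stay
bounded and that $p_\lambda$ and $p_\mu$ converge to measures without atoms.

\begin{lemma}
\label{lem:gap}
If $d\leq N^{1/4}$, $Y\in\Hi_d$ and $\tr Y=0$, then
\[
\|Y\|_2\leq C\big(\|[A,Y]\|_2+\|[B,Y]\|_2\big).
\]
\end{lemma}

\begin{proof}
We may assume $d\geq1$. The operator $\Omega_AY=\frac1N\sum E_{ij}\partial_{ji}Y$
acts on each column of $Y$ as the Perelomov--Popov matrix of the representation
$\A$. A signature of degree at most $d$ has all its addable boxes within $O(d/N)$ of
$0$ or of $-1$. Thus $\Omega_A=-L_A+O(d/N)$ on $\Hi_d$, where $L_A$ is the spectral
projection for the eigenvalues near $-1$. Define $\Omega_B$ and $L_B$ in the same
way, and put $L_A'Y=(L_A(Y^*))^*$.

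Let $a$ be a fixed polynomial in $A$, centered so that $\tr a=0$. We first show
that
\begin{equation}
\label{eq:pingpong}
(1-L_A)\,a\,(1-L_A)=O(d/N)\quad\text{on }\Hi_d,
\end{equation}
where $a$ acts by left multiplication. The operators
$\nabla_{ji}Y=E_{ji}Y+\partial_{ji}Y$ commute with $a$ and with $\Omega_A$, and
$1+\Omega_A=\frac1N\sum E_{ij}\nabla_{ji}$. Hence
\begin{equation}
\label{eq:Omega}
(1+\Omega_A)\,aY=\frac1N\sum_{i,j}E_{ij}\,a\,\nabla_{ji}Y.
\end{equation}
For $Y=x\in\A_d$ the terms $E_{ji}x$ contribute $(\tr a)x=0$. The transpose of the
rest is $N^{-1}a^T$ times the matrix $(\partial_{ji}x)_{j,i}$, whose $L^2$ norm is at
most $C\sqrt d\,\|x\|_2$. By \eqref{eq:transpose}, $\|a^T\|\leq C$. Therefore
$\|(1-L_A)ax\|_2\leq C\sqrt d\,\|x\|_2/N$. Applying this to $a^*$ and taking
adjoints, we get
\[
\|\tr(aT)\|_2\leq C\sqrt d\,\|T\|_2/N\qquad(T\in\Hi_d,\ L_AT=0).
\]
Now let $L_AY=0$. The $(i,l)$ entry of \eqref{eq:Omega} is $\tr(aT^{il})$, where the
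$j$-th column of $T^{il}$ is the $l$-th column of $\nabla_{ji}Y$. We have
$L_AT^{il}=0$ and $\sum\|T^{il}\|_2^2=\sum\|\nabla_{ji}Y\|_2^2\leq CNd\,\|Y\|_2^2$.
This proves \eqref{eq:pingpong}.

Next, let $\mathcal N$ be the degree for the action $\partial_{ij}$ on $\Hi$, and let
$\mathcal N'$ be the degree for the action $[E_{ij},\cdot\,]+\partial_{ij}$. These two
operators commute. Comparing the Casimir operators of the two actions gives
\[
K:=\mathcal N+1-\mathcal N'=\tr+L_A+L_A'+O(d^2/N).
\]
Left multiplication by a function of $A$ preserves $\mathcal N'$. Hence it maps
$\ker K$ into the spectral subspace $\{K\leq1\}$.

Suppose that the lemma fails. Pass to the Hilbert space ultraproduct, along the
offending values of $N$, of the bounded sequences in $\Hi_d$ with $d=O(N^{1/4})$. It
contains a unit vector $Y$ with $\tr Y=0$ which commutes with $A$ and $B$. The
relations above become exact, and they extend to continuous functions of $A$. The
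spectrum of $\Omega_A+\Omega_B$ lies in $\{0,-1\}$ too, since this is the
Perelomov--Popov matrix of the diagonal action. Hence $L_A+L_B\leq1$.

Since the limit of $p_\lambda$ has no atoms, some continuous function $a$ of $A$ is
unitary with $\tr a^j=0$ for all $j\neq0$. By \eqref{eq:pingpong} the projections
$a^{-j}L_Ba^j$ are mutually orthogonal. Right multiplication by $a$ commutes with
$L_B$, so
\[
\|L_B(a^jY)\|_2=\|L_B(Ya^j)\|_2=\|L_BY\|_2\quad\text{for all }j.
\]
Therefore $L_BY=0$. By symmetry $L_AY=0$, and the same argument for $Y^*$ gives
$L_A'Y=0$. Thus $KY=0$, and $aY$ lies in $\{K\leq1\}$. On the other hand,
\eqref{eq:pingpong} puts $aY$ in the range of $L_A$ and $Ya$ in the range of $L_A'$.
Since $aY=Ya$, we get $\langle K(aY),aY\rangle\geq2$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:parts}
Let $d\leq\log^3N$. Every $Y\in\Hi_d$ with $\tr Y=0$ has a decomposition, linear in
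$Y$,
\[
Y=\sum_{1\leq j\leq\log^2N}I_jY+[A,T_1]+[B,T_2]+Y',
\]
in which $I_jY\in\A_{d+2j}$,
\[
\|I_jY\|_2\leq\frac{C\sqrt{d+j}\,e^{-cj}}{N}\,\|Y\|_2,\qquad
\|Y'\|_2\leq e^{-c\log^2N}\|Y\|_2.
\]
\end{lemma}

\begin{proof}
Let $\mathcal TY=Y-\theta[A,[A,Y]]-\theta[B,[B,Y]]$, where $\theta>0$ is a small
constant. By Lemma \ref{lem:gap}, $\|\mathcal TY\|_2\leq e^{-c}\|Y\|_2$ for the
matrices $Y$ considered there. Put $Y_0=Y$, $I_jY=\tr\mathcal TY_{j-1}$ and
$Y_j=\mathcal TY_{j-1}-I_jY$, and let $Y'$ be the last of the $Y_j$. Then
$Y_j\in\Hi_{d+2j}$, $\tr Y_j=0$ and $\|Y_j\|_2\leq e^{-cj}\|Y\|_2$. The bound on $I_jY$
follows from the identity $\tr[A,T]=N^{-2}\sum\partial_{ji}T_{ji}$, which gives
$\|\tr[A,T]\|_2\leq C\sqrt d\,\|T\|_2/N$ for $T\in\Hi_d$, and from its analogue
for $B$.
\end{proof}

\begin{lemma}
\label{lem:derivatives}
Let $\varphi$ be harmonic on the sizes up to $n$, with $|\varphi|\leq1$.
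\begin{enumerate}
\item If $F(\kappa)=\sum_\nu P_{\lambda\kappa}(\nu)\varphi(\nu)$ and
$|\lambda|+|\mu|+k\leq n$, then $\|D_kF(\mu)\|_2\leq C_kN^{-k}$. This is uniform over
all $\mu$ which are $c$-close to a given regular shape.
\item If $n-|\kappa|\geq tN^2/2$, then $\|D_k\varphi(\kappa)\|_2\leq C_{k,t}N^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varphi_k$ be the action of $\varphi$ on
$(\C^N)^{\otimes k}\otimes V_\lambda\otimes V_\mu$. It commutes with the copies of $A$
and $B$ attached to the $k$-th factor, and its partial trace over this factor is
$\varphi_{k-1}$. Let $Y\in M_N(\C)^{\otimes k}\otimes\A_d$ have all $k$ partial traces
equal to zero. Lemma \ref{lem:parts}, applied in the $k$-th factor, gives
\begin{equation}
\label{eq:parts}
\tau(\varphi_kY)=\sum_j\tau\big(\varphi_{k-1}\,(\mathrm{id}\otimes I_j)Y\big)
+\tau(\varphi_kY').
\end{equation}
Tensoring with the identity does not change the norm of a map between Hilbert
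spaces, and the other partial traces remain zero. Iterating, we get
$|\tau(\varphi_kY)|\leq C_{k,d}N^{-k}\|Y\|_2$ for fixed $d$.

Take $Y=D_kF(\mu)$. It commutes with $U(N)$ on $(\C^N)^{\otimes k}\otimes V_\mu$, so its
entries lie in $\A_k$. The partial trace of $\varphi_k$ over $V_\lambda$ is
$F_{\{1,\dots,k\}}$, so $\tau(\varphi_kY)=\|Y\|_2^2$. This proves the bound. It is uniform
because, by Lemma \ref{lem:HS}(1), it applies to every sequence of $c$-close
signatures.

(2) Let $m=n-|\kappa|$. The operator $\varphi_{\{1,\dots,m\}}$ is the orthogonal sum,
over $S\subset\{1,\dots,m\}$, of copies of $D_{|S|}\varphi(\kappa)$. Hence
$\binom mk\|D_k\varphi(\kappa)\|_2^2\leq1$.
\end{proof}

\subsection{Key lemmas: insensitivity to the fine structure}

In this subsection we fix a regular shape $\rho$, an exponent $c$, and a sequence
of functions $F$, harmonic on the sizes up to $n=n(N)$. We assume that for every $k$
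\begin{equation}
\label{eq:hypothesis}
\|D_kF(\kappa)\|_2\leq C_kN^{-k}\quad
\text{if $\kappa$ is $\tfrac c5$-close to $\rho$ and $|\kappa|\leq n-k$}.
\end{equation}
All estimates depend on $F$ only through the constants $C_k$. Let $\eps_0\leq c/10$
be given by Lemma \ref{lem:HS}(1) for $\frac c5$-close signatures. Put
$M=\lfloor N^{\eps_0/5}\rfloor$, and let $I_N$ be the $2N^{-c/5}$-neighborhood of
$[\alpha,\beta]$. For an addable box $b$ we put
\[
\psi_\kappa(b)=N\big(F(\kappa+b)-F(\kappa)\big).
\]
The case $k=1$ of \eqref{eq:hypothesis} says that $\int\psi_\kappa^2\,dp_\kappa\leq C$.
The higher derivatives control the divided differences of $\psi_\kappa$.

\begin{lemma}
\label{lem:divided}
For $k\geq2$ and $\kappa$ as in \eqref{eq:hypothesis},
\[
\sum\big|\psi_\kappa[b_1,\dots,b_k]\big|^2\,p_\kappa(b_1)\cdots p_\kappa(b_k)\leq C_k',
\]
where the sum runs over the addable boxes at mutual distances at least $N^{-1/2}$.
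\end{lemma}

\begin{proof}
Consider the multiplicity space of $V_{\kappa+b_1+\dots+b_k}$ in
$(\C^N)^{\otimes k}\otimes V_\kappa$. An ordering of the tensor factors and an
ordering of the boxes determine a unit vector in it, up to a phase. Let $v$
correspond to the factors $1,\dots,k$ and the boxes $b_1,\dots,b_k$. Let $w$
correspond to the factors $k-1,\dots,1,k$ and the boxes $b_k,\dots,b_2,b_1$.

Let $B_j$ be the Perelomov--Popov matrix of $V_\kappa$ attached to the $j$-th factor,
where $j<k$. Its spectrum on $v$ lies in $\{b_1,\dots,b_j\}$, and its spectrum on $w$
lies in $\{b_{j+1},\dots,b_k\}$. It commutes with $F_S$ if $j\in S$ or
$S=\emptyset$. Therefore only $S=\{k\}$ contributes to
$\langle w,D_kF(\kappa)v\rangle$. This matrix element is thus a linear combination
of the values $F(\kappa+b_j)$, with coefficients which do not depend on $F$, harmonic
or not.

To find the coefficients, take the polynomial function $F$ whose increments are
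$F(\kappa+b)-F(\kappa)=(Nb)^{j-1}$. It comes from a central element of the enveloping
algebra with the leading term $\frac1j\sum e_{i_1i_2}\cdots e_{i_ji_1}$. Its derivative
$D_kF$ is zero for $j<k$, and for $j=k$ it is the sum $\mathcal C$ of all $k$-cycles
permuting the tensor factors. It follows that for every $F$
\[
\langle w,D_kF(\kappa)v\rangle
=\langle w,\mathcal Cv\rangle\,N^{-k}\,\psi_\kappa[b_1,\dots,b_k].
\]
By Young's orthogonal form, permuting the factors has the same effect on these
vectors as permuting the boxes, up to $O(N^{-1/2})$. The assignments of boxes to
factors in $v$ and $w$ differ by a $k$-cycle, so $|\langle w,\mathcal Cv\rangle|\to1$.
We sum the squares over the isotypic components and use \eqref{eq:weights}.
\end{proof}

\begin{lemma}
\label{lem:smooth}
Fix $\ell$. For every $\frac c4$-close $\kappa$ with $|\kappa|\leq n-M$ there is a
polynomial $\Psi_\kappa$ of degree less than $M$, with
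$\|\Psi_\kappa\|_{C^\ell(I_N)}\leq C$, such that for every addable box $b$
\[
\psi_\kappa(b)=\Psi_\kappa(b)+O(N^{-2}),\qquad
\sup_{I_N}|\Psi_{\kappa+b}-\Psi_\kappa|\leq CM^3/N.
\]
\end{lemma}

\begin{proof}
The construction applies to every signature as in \eqref{eq:hypothesis}, and in
particular to $\kappa+b$. Fix a large $k$. Let $I$ be an interval centered in
$[\alpha,\beta]$, with length between $N^{-\eps_0/2}$ and a small constant. Within the
distance $C|I|$ from $I$ choose $k-1$ subintervals of $[\alpha,\beta]$ of length $|I|$,
separated by $|I|$ from $I$ and from each other. Each has mass at least
$C^{-1}|I|^{3/2}$. By Lemma \ref{lem:divided} we can pick one box $b_j$ in each of them
so that
\[
\int_I\big|\psi_\kappa[b_1,\dots,b_{k-1},b]\big|^2dp_\kappa(b)\leq C|I|^{-3(k-1)/2}.
\]
Let $g_I$ be the polynomial interpolating $\psi_\kappa$ at these boxes. Newton's
formula gives
\begin{equation}
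\label{eq:local}
\|\psi_\kappa-g_I\|_{L^2(I,\,p_\kappa)}\leq C|I|^{(k-1)/4}.
\end{equation}

By Lemma \ref{lem:HS}(1), a polynomial $g$ of degree less than $k$ satisfies
$\sup_I|g|\leq C|I|^{-3/4}\|g\|_{L^2(I,\,p_\kappa)}$. Hence the $g_I$ are bounded on the
largest scale, and $\sup_I|g_I-g_{I'}|\leq C|I|^{k/4-1}$ if $I\subset I'$ have comparable
lengths. Summing over dyadic scales, we see that the derivatives of $g_I$ of order
less than $k/4-1$ are bounded on $I$. Glue the $g_I$ on the smallest scale with a
partition of unity. The resulting function on $I_N$ has the same derivatives
bounded. For large $k$ it differs from $\psi_\kappa$ by $O(N^{-2})$ at every addable
box, by \eqref{eq:local} and \eqref{eq:weights}. Let $\Psi_\kappa$ be its Chebyshev
series on $I_N$, truncated below the degree $M$. For large $k$ the truncation error is
$O(N^{-2})$ in $C^\ell$.

For distinct addable boxes $a,b$ put $\Theta(a,b)=\psi_{\kappa+a}(b)-\psi_\kappa(b)$, and
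put $\Theta(a,a)=0$. This function is symmetric. For $a\neq b$ the number
$\Theta(a,b)/N$ is the normalized trace of $D_2F(\kappa)$ on the isotypic component
$\kappa+a+b$. Hence $\|\Theta\|_{L^2(p_\kappa\otimes p_\kappa)}\leq C/N$.

By Markov's inequality, a polynomial of degree less than $M$ exceeds half of its
maximal modulus on an interval of length $C^{-1}M^{-2}$. This interval has mass at
least $C^{-1}M^{-3}$, even after one atom is removed. So
$\Delta(a)=\sup_{I_N}|\Psi_{\kappa+a}-\Psi_\kappa|$ satisfies
\[
\Delta(a)\leq CM^{3/2}\big(\|\Theta(a,\cdot)\|_{L^2(p_\kappa)}+N^{-2}\big).
\]
This first gives $\|\Delta\|_{L^2(p_\kappa)}\leq CM^{3/2}/N$. By symmetry
$|\Theta(a,b)|\leq\Delta(b)+O(N^{-2})$, and a second application gives
$\Delta(a)\leq CM^3/N$.
\end{proof}

\begin{lemma}
\label{lem:insensitive}
For every $\ell$, and uniformly in $c$-close signatures $\kappa,\kappa'$ of size at most
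$n$,
\[
|F(\kappa')-F(\kappa)|\leq C_\ell\,\|X_{\kappa'}-X_\kappa\|_{(\ell)}+o(1).
\]
\end{lemma}

\begin{proof}
We may assume $\ell\geq3$. We join $\kappa$ to $\kappa'$ by a path along which the first
$M$ moments move almost on a straight line.

First we make room. A $\frac c5$-close signature has at least $C^{-1}N^{\eps_0}$ addable
boxes, hence as many removable ones. So one of the latter has
$q_\kappa(b)\leq CN^{-\eps_0}$. Since $p_{\kappa-b}(b)\,q_\kappa(b)=N^{-2}$, the case $k=1$ of
\eqref{eq:hypothesis} shows that removing it changes $F$ by $O(N^{-\eps_0/2})$. We
remove $M^2$ such boxes in turn from each of $\kappa$ and $\kappa'$. This changes both
sides of the claim by $o(1)$, so we may assume that the sizes are at most $n-M^2$.

Let $t_1,\dots,t_M$ be the Chebyshev nodes of $[\alpha,\beta]$, and let $L_j$ be their
Lagrange polynomials. On $I_N$ we have $|L_j|\leq C$ and $|L_j'|\leq CM^2$. We view
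signed measures $\xi$ as functionals on polynomials of degree less than $M$, with the
coordinates $\xi(L_j)$ and the norm $|\xi|=\sum_j|\xi(L_j)|$. Thus $|\delta_b|\leq CM$.
Let $\xi=\sum_b\big(h_{\kappa'}(b)-h_\kappa(b)\big)\delta_b$, so that
$|\xi|\leq CMN^{2-c}$.

Put $w=N^{-c/3}$ and define the zones $J_j=[t_j-2w,t_j-w]$ and $J_j'=[t_j+w,t_j+2w]$.
They are disjoint, and $|\delta_b-\delta_{t_j}|\leq\frac14$ for $b\in J_j\cup J_j'$. Between
the extreme zones the density of $\rho$ lies between $C^{-1}M^{-1}$ and $1-C^{-1}$. This
has two consequences.

\begin{itemize}
\item For $\kappa$ and $\kappa'$, each half of a zone contains at least $C^{-1}Nw/M$ occupied
sites and as many empty ones. So inside the zone we can fix a chain of successive
additions of boxes, and a chain of successive removals, each of length
$C^{-1}(Nw/M)^2\gg M^2N^{2-c}$. We join them into one chain.
\item There is a signature $\tilde\kappa$ whose height function equals $h_\kappa$ on every
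$J_j$, equals $h_{\kappa'}$ on every $J_j'$, and lies between the two. Indeed, since
$Nw/M\gg N^{1-c}$, the required drop between consecutive zones lies between zero and
the number of sites. We interpolate arbitrarily and take the median with $h_\kappa$
and $h_{\kappa'}$.
\end{itemize}

The path has two stages. In the first stage we go from $\kappa$ to $\tilde\kappa$ through
the minimum of their height functions. This takes $O(N^{2-c})$ steps and does not
touch the zones $J_j$. In the second stage we go in the same way from the signature
reached to $\kappa'$, which does not touch the zones $J_j'$. We append to the second
stage $\lceil N^{2-c}\rceil$ idle steps, during which a parameter $\theta$ increases
evenly from $0$ to $1$.

After each of these prescribed steps we make corrections. Let $\Er$ be the signed
sum of the $\delta_b$ over all boxes added and removed so far, minus $\theta\xi$. As long
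as some $|\Er(L_j)|\geq1$, we move by one box along the chain of $J_j$ (in the first
stage) or of $J_j'$ (in the second), in the direction which reduces this coordinate.
A correction lowers $|\Er|$ by at least $\frac34$, and a prescribed step raises it by at
most $CM$. Thus $|\Er|\leq CM$ throughout. The first stage has $O(MN^{2-c})$ corrections,
so the second has $O(MN^{2-c})$ prescribed steps and $O(M^2N^{2-c})$ corrections. The
chains are therefore never exhausted. All signatures on the path are
$\frac c4$-close, and their sizes are at most $n-M^2+CM$.

The path ends at $\kappa'$ with $n_j$ boxes all added, or all removed, in each zone $J_j'$.
At that point $\frac34\sum n_j\leq|\Er|\leq M$. By Lemma \ref{lem:smooth}, undoing these
changes costs $O(M/N)$.

Let $\theta_i$ and $\Er_i$ be the values after $i$ steps of either kind. Let $\Psi_i$ be the
polynomial of the smaller of the two signatures in the next step. There are
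$T=O(M^2N^{2-c})$ steps, and Lemma \ref{lem:smooth} gives
\[
F(\kappa')-F(\kappa)=\frac1N\sum_i(\theta_{i+1}-\theta_i)\,\xi(\Psi_i)
+\frac1N\sum_i(\Er_{i+1}-\Er_i)(\Psi_i)+o(1).
\]
Summation by parts bounds the second term by $O(M/N+TM^4/N^2)=o(1)$. In the first
term, $\xi(\Psi_i)/N=(X_{\kappa'}-X_\kappa)(g_i)+O(1/N)$, where $g_i$ is a primitive of
$\Psi_i$ on $I_N$, extended to $\R$ with bounded $C^\ell$ norm. The lemma follows.
\end{proof}

\subsection{Key lemmas: fluctuations}

We begin with the tensor product. The proof adapts the resolvent method of Pastur
and Vasilchuk \cite{PV} to non-commutative entries.

\begin{lemma}
\label{lem:tensor}
If $\lambda$ and $\mu$ follow $\rho_1$ and $\rho_2$, then $P_{\lambda\mu}$ tracks $\rho$.
\end{lemma}

\begin{proof}
We may assume $\im z\geq N^{-c'}$ for a small $c'$, since otherwise the bounds are
trivial. Let $R=(z-A-B)^{-1}$ and $g=\tau(R)$. On the $\nu$-isotypic component
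$\tr R=\Pi_\nu(z)-1$. Applying \eqref{eq:transpose} for $A+B$ to $YR$, where $Y=1$ or
$Y=A$, gives
\[
\big(z+1-(A+B)^T\big)(YR)^T=Y^T+\tr(YR).
\]
Hence $R^T$ and $(AR)^T$ have norms $O_\eta(1)$.

Let $|f|\leq1$ and $x=\tr(f(B)R)$. We have $\partial_{ij}R=RAE_{ij}R-RE_{ij}AR$, and
$\tr(SE_{ij}T)=(S^TT^T)_{ij}/N$ for any $S,T\in\Hi$. Since transposition preserves
$\|\cdot\|_2$, it follows that $\sum\|\partial_{ij}x\|_2^2=O_\eta(1/N)$. The operator $x$
commutes with $U(N)$, so its component of degree zero for $\partial$ is a scalar. The
gap of the Casimir operator gives $\|x-\tau(x)\|_2=O_\eta(1/N)$. For $f=1$ this is the
variance bound. It applies also to $\tr(AR)=\tr((z-B)R)-1$. Moreover,
$[B,x]=-\frac1N\sum E_{ij}\partial_{ji}x$ has $L^2$ norm $O_\eta(N^{-2})$.

The identity $\sum\tau\big(\partial_{ij}(f(B)RE_{ji})\big)=0$ reads
\[
\tau\big(f(B)RA\,\tr R\big)=\tau\big(\tr(f(B)R)\,\tr(AR)\big).
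\]
Substitute $RA=R(z-B)-1$, commute $z-B$ with $\tr R$, and factorize both sides by the
variance bound. With $w_2=z-\tau(AR)/g$ we obtain
\[
\tau\big(f(B)(w_2-B)R\big)=\tau\big(f(B)\big)+O_\eta(N^{-2}).
\]
Equivalently, $\sum_bp_\mu(b)\,|(w_2-b)g_b-1|=O_\eta(N^{-2})$, where
$g_b=\tau(1_{\{b\}}(B)R)/p_\mu(b)$. Each $g_b$ is the Cauchy transform of a probability
measure with bounded support, so $\im(1/g_b)\geq\eta$ and $1/g_b=O_\eta(1)$. Hence
$\im w_2\geq\eta/2$, and
\[
g=G_{p_\mu}(w_2)+O_\eta(N^{-2})=G_{\sigma_2}(w_2)+O_\eta(N^{-1-c}).
\]
The same holds for $w_1=z-\tau(BR)/g$ and $\sigma_1$, and $w_1+w_2=z+1/g$. So $w_1,w_2$
solve \eqref{eq:subordination} up to $O_\eta(N^{-1-c})$.

The map $\omega\mapsto z+u_2(z+u_1(\omega))$ sends the upper half-plane into
$\{\im\omega\geq\eta,\ |\omega|\leq C/\eta\}$. By the Schwarz lemma it contracts the
hyperbolic metric by a factor $1-C^{-1}\eta^C$. Therefore $w_1-\omega_1$, and hence
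$g-G_\sigma$, is $O_\eta(N^{-1-c})$.
\end{proof}

\begin{lemma}
\label{lem:invertible}
The matrix $\Sigma$ is invertible.
\end{lemma}

\begin{proof}
As $1-\Sigma$ is compact, it suffices to show that $\Sigma a=0$ implies $a=0$. Such a
vector $a=(1-\Sigma)a$ decays exponentially. So $f=\sum_{k\geq2}a_kf_k$ is analytic near
$[\alpha,\beta]$, and we extend it to a smooth function with compact support. By the
central limit theorem, Lemmas \ref{lem:HS} and \ref{lem:tensor}, and polynomial
approximation, $\E X_\nu(f)^2\to0$ under $P_{\lambda\mu}$.

Let $\varphi_1$ be the action of the function $\kappa\mapsto X_\kappa(f)$ on
$\C^N\otimes V_\lambda\otimes V_\mu$. Then $\varphi_1=X_\nu(f)+f'(A+B)/N+O(N^{-3})$, so
$\|\tr\varphi_1\|_2\to0$. Apply \eqref{eq:parts} with $k=1$ to
$Y=g(A+B)-\tr g(A+B)$, where $g$ is a polynomial. It gives $N\tau(\varphi_1Y)\to0$. But
this quantity tends to the covariance of $f'$ and $g$ under $\sigma$. Hence $f'$ is
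constant on $[\alpha,\beta]$, and $a=0$.
\end{proof}

\begin{lemma}
\label{lem:growth}
Let $\kappa_0$ track a regular shape $\rho$, and let $\kappa_j$ be obtained from it by $j$
steps of $U$, where $j/N^2$ is at most a small constant. Then $\kappa_j$ tracks
$\rho_{j/N^2}$, uniformly in $j$. If $\kappa_0$ follows $\rho$, the amplitude is
$\sqrt j/N+N^{-c}$. If $j=O(N)$, the modes of $\kappa_j$ around $\rho_{j/N^2}$ differ from
those of $\kappa_0$ around $\rho$ by $o(1)$ in probability.
\end{lemma}

\begin{proof}
Fix $z$ with $\im z>0$. Put $y_*=y_{j/N^2}(z)$ and $z_i=z-(j-i)y_*/N^2$. By
\eqref{eq:flow}, $y_{i/N^2}(z_i)=y_*$. Since $\im y_*<0$, we have $\im z_i\geq\im z$. Let
$\Er_i=\Pi_{\kappa_i}(z_i)-y_*$. By \eqref{eq:Pi} and $\int(z-b)^{-2}dp_\kappa=-\Pi_\kappa'$,
\[
\Er_{i+1}=\big(1-N^{-2}\,\Pi_{\kappa_i}'(z_i)\big)\Er_i
+\mathcal M_{i+1}-\mathcal M_i+O_\eta(N^{-4}),
\]
where $\mathcal M$ is a martingale with $\mathcal M_0=0$ and increments $O_\eta(N^{-2})$. As
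long as $|\Er_i|\leq\eta$,
\[
|\Pi_{\kappa_i}'(z_i)|\leq\frac{|\im\Pi_{\kappa_i}(z_i)|}{\im z_i}
\leq1+\frac{|\im y_*|}{\im z_i},
\]
and the sum over $i<j$ of the right-hand sides is at most $N^2\log(C/\eta)$. Put
$\Lambda=|\Er_0|+\max_i|\mathcal M_i|+N^{-2}$. Gronwall's lemma gives
$\Er_j=O_\eta(\Lambda)$ if $\Lambda\leq C^{-1}\eta^C$, and otherwise this bound is trivial.
Doob's inequality now gives the second moment bounds.

In the recursion we may then replace $\Pi_{\kappa_i}'$ by $y_{i/N^2}'$. By these bounds and
Cauchy's estimate, the error is $O_\eta(N^{-4})$ in expectation. Gronwall's lemma gives
$\E\,\Er_j=O_\eta(N^{-1-c})$. Finally, for $j=O(N)$ we have $z_0-z=O(1/N)$, and $\Er_j-\Er_0$
is $O_\eta(N^{-3/2})$ in $L^2$. The last claim follows as in Lemma \ref{lem:HS}.
\end{proof}

For the Coulomb gas we use Nekrasov's equation, in the manner of Borodin, Gorin
and Guionnet \cite{BGG}. Let $\Gamma$ be a contour which surrounds $W$ closely.

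\begin{lemma}
\label{lem:gas}
Uniformly for small $s$, the gas $Q_s$ tracks $\rho_s$, and its modes converge in law to
$\gamma$. On $\Gamma$ we have $\E|\Pi_\nu-y_s|^2=O(N^{-2})$ and $\E\,\Pi_\nu-y_s=O(N^{-2})$.
\end{lemma}

\begin{proof}
We omit $s$. The function $V(x)-2\int\log|x-u|\,d\rho(u)$ is constant on the support and
strictly larger on the rest of $W$. So $\rho$ is the equilibrium measure. By the large
deviation estimates for discrete Coulomb gases (see \cite{Joh} and \cite{BGG}), the
empirical measure converges to $\rho$, and the probability of a position near an
endpoint of $W$ is $O(e^{-cN})$. This remains true if $V$ is perturbed by $O(1/N)$.

The positions form a determinantal process with a projection kernel $\mathcal K$, whose
commutator with multiplication by $x$ has rank two. Hence
\[
\Var X_\nu(f)=\tfrac12\sum_{x,x'}|f(x)-f(x')|^2\mathcal K(x,x')^2\leq C\sup_W|f'|^2.
\]
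It follows that $\Var\Pi_\nu=O_\eta(N^{-2})$ and
$\E\,\Pi_\nu^{-1}=1/\E\,\Pi_\nu+O_\eta(N^{-2})$. On $\Gamma$ these bounds hold without the
factor $\eta^{-C}$.

Put
\[
\phi_N(z)=\exp\big(NV(z+\tfrac1{2N})-NV(z-\tfrac1{2N})\big)=\phi(z)+O(N^{-2}).
\]
If $\nu$ and $\nu+b$ both lie in the support of $Q$, then
\begin{equation}
\label{eq:balance}
Q(\nu)\,p_\nu(b)=Q(\nu+b)\,q_{\nu+b}(b)\,\phi_N(b).
\end{equation}
So the residues of $H_N=\E\,\Pi_\nu+\phi_N\,\E\,\Pi_\nu^{-1}$ cancel, except for
exponentially small ones at the ends of $W$. Write $\E\,\Pi_\nu=ye^\vartheta$ on and outside
$\Gamma$. Then $\vartheta\to0$ uniformly, $\vartheta=O(z^{-2})$ at infinity, and on $\Gamma$
\begin{equation}
\label{eq:nekrasov}
(H_N-H)/\tilde H=(\zeta-\zeta^{-1})\,\vartheta+O(|\vartheta|^2+N^{-2}).
\end{equation}
Apply the Cauchy projection onto the functions which are holomorphic outside $\Gamma$ and
vanish at infinity. It is bounded on $L^2(\Gamma)$, it fixes $(\zeta-\zeta^{-1})\vartheta$, and
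it annihilates the left-hand side up to $O(e^{-cN})$. Hence $\vartheta$ and $H_N-H$ are
$O(N^{-2})$ in $L^2(\Gamma)$. Using slightly smaller and larger contours, we get the same
uniform bound for $\vartheta$ on and outside $\Gamma$, and $H_N-H=O_\eta(N^{-2})$ inside. So
inside $\Gamma$
\[
(\E\,\Pi_\nu-y)(\E\,\Pi_\nu-\phi/y)=O_\eta(N^{-2}).
\]
The two roots differ by at least $C^{-1}\eta$. By continuity along vertical segments
starting on $\Gamma$, we get $\E\,\Pi_\nu-y=O_\eta(N^{-2})$.

Finally, tilt $Q$ by $e^{X_\nu(f)}$, where $f=\sum a_kf_k$ is a real polynomial. This
replaces $V$ by $V-f/N$. Up to a function holomorphic inside $\Gamma$, it replaces
$\vartheta$ by $\vartheta+f'/(2N)$ in the main term of \eqref{eq:nekrasov}. The projection
gives $N\vartheta\to-\partial_z\sum a_k\zeta^{-k}/\sqrt k$. The Cauchy transform of $X_\nu$ is
$-\partial_z\sum X_k\zeta^{-k}/\sqrt k$, so the tilted mean of $X_k$ tends to $a_k$. Hence
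the Laplace transform of the modes converges to that of $\gamma$.
\end{proof}

\begin{lemma}
\label{lem:evolution}
Let $\Phi$ be a function of finitely many variables, bounded in $C^2$. Let $\Phi_s(\nu)$ be
its value on the fluctuations of fixed polynomials around $\rho_s$.
\begin{enumerate}
\item For small $s$ and $s'=s+N^{-2}$ we have
$\|(\Phi_sQ_s)U-\Phi_{s'}Q_{s'}\|_1\leq C_\Phi N^{-2}$.
\item Up to a measure of norm $O(e^{-cN})$ we have $(\Phi_0Q)U=(\Phi_0+\Er)Q$, where
$\|\Er\|_{L^2(Q)}\leq C_\Phi/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We ignore the exponentially small contribution of the ends of $W$. By
\eqref{eq:balance},
\begin{equation}
\label{eq:backward}
\big((\Phi_sQ_s)U\big)(\nu)=Q_s(\nu)\sum_bq_\nu(b)\,\phi_N(b)\,\Phi_s(\nu-b).
\end{equation}
Let $\mathcal X(z)$ be the Cauchy transform of the fluctuation around $\rho_s$, and put
$\Xi^2=1+\int_\Gamma|\mathcal X|^2|dz|$. By Lemma \ref{lem:gas}, $\E\,\Xi^2\leq C$. For a
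polynomial $g$,
\begin{align*}
\sum_bq_\nu(b)\phi_N(b)g(b)
&=-\frac1{2\pi i}\oint_\Gamma\frac{g\,\phi_N}{\Pi_\nu}\,dz\\
&=\frac1{2\pi i}\oint_\Gamma g\,(y_s-H_s)\Big(1-\frac{\mathcal X}N\Big)dz+O(\Xi^2/N^2).
\end{align*}
This equals $\int g\,d\sigma_s+O(\Xi/N)$. For $g=1$ it equals
$1+X_\nu(H_s)/N+O(\Xi^2/N^2)$. Since $\Phi_0(\nu-b)=\Phi_0(\nu)+O(1/N)$, part (2) follows.

By \eqref{eq:burgers}, the fluctuation of a polynomial $f$ at $\nu-b$ around $\rho_s$
exceeds that at $\nu$ around $\rho_{s'}$ by $\big(\int f'd\sigma_s-f'(b)\big)/N+O(N^{-3})$. Expand
$\Phi_s(\nu-b)$ around $\Phi_{s'}(\nu)$. By the previous computation the linear term
contributes $O(\Xi/N^2)$ to the sum in \eqref{eq:backward}. This sum is therefore
\[
\Phi_{s'}(\nu)\big(1+X_\nu(H_s)/N\big)+O(\Xi^2/N^2).
\]
On the other hand, \eqref{eq:burgers} gives $\partial_sV_s'=-H_s'$. So $Q_{s'}/Q_s$ is
proportional to $\exp\big(X_\nu(H_s)/N+O(N^{-2})\big)$. Since $\E X_\nu(H_s)=O(1/N)$ by Lemma
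\ref{lem:gas}, this ratio also equals $1+X_\nu(H_s)/N+O(\Xi^2/N^2)$. Part (1) follows.
\end{proof}

\section{Applications of the main theorem}
\label{sec:applications}

\subsection{Contiguity}

Every property which holds with high probability for the conditioned Coulomb gas,
on whatever scale, holds for a random component of the tensor product, and
conversely.

\begin{corollary}
\label{coro:contiguity}
Under the assumptions of Theorem \ref{theo:main}, a sequence of sets of signatures has
probability tending to zero under $P_{\lambda\mu}$ if and only if it has probability tending
to zero under $Q$ conditioned on $|\nu|=|\lambda|+|\mu|$.
\end{corollary}

\begin{proof}
The estimate \eqref{eq:slices} holds with $\Rr_\delta$ replaced by any function $g$ of
finitely many of the modes $X_2,X_3,\dots$ which is bounded in $C^2$. Sum it over $j$, use
Lemma \ref{lem:gas}, and let $\eps\to0$. This gives $\sum_\nu g\,\hat Q\to\int g\,d\gamma$. So
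$\hat Q$ has mass $1+o(1)$, and under it these modes converge in law to $\gamma$.

If $\hat Q(S_N)\to0$, then $P(S_N)\to0$ by \eqref{eq:goal}, because $\Rr_\delta$ is bounded. If
$P(S_N)\to0$, then \eqref{eq:goal} gives
$\limsup\hat Q(S_N)\leq\gamma(\Rr_\delta\leq\sqrt\delta)+O(\sqrt\delta)$. This tends to zero with
$\delta$, since $\Rr>0$.
\end{proof}

\subsection{Stability of the decomposition}

The first step of the proof needs almost no assumption on $\lambda$.

\begin{corollary}
Suppose that the positions of $\lambda$ stay bounded and that $p_\lambda$ converges to a
measure without atoms. Let $\mu$ and $\mu'$ have the same size and be $c$-close to a regular
shape. Then, for every $\ell$,
\[
\|P_{\lambda\mu}-P_{\lambda\mu'}\|_1\leq C_\ell\,\|X_\mu-X_{\mu'}\|_{(\ell)}+o(1).
\]
\end{corollary}

\begin{proof}
Combine Lemmas \ref{lem:derivatives}(1) and \ref{lem:insensitive}, and take the supremum
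over $\varphi$.
\end{proof}

Thus $N^{2-c}$ boxes of $\mu$ may be rearranged without changing the typical normalized
multiplicities, provided that the smooth linear statistics are preserved.

\subsection{Toy example: the shapes of tensor powers of $\C^N$}

Let $\sigma_i$ be the semicircle law whose mean and variance both equal $v_i>1$. This
corresponds to the limit shape of $(\C^N)^{\otimes v_iN^2}$. Put $v=v_1+v_2$ and
$\theta_i=v_i/v$. Then
\[
r=\sqrt v,\qquad G_\sigma=\frac1{r\zeta},\qquad
\omega_i=v_i+r\Big(\zeta+\frac{\theta_i}\zeta\Big),\qquad V'(x)=\log\frac{1+x}v.
\]
By \eqref{eq:Sigma}, the matrix $\Sigma$ is diagonal with the entries $1-a_k$, where
$a_k=\theta_1^k+\theta_2^k$. The Gaussian factor in Theorem \ref{theo:main} becomes
\[
\Rr(X)=\prod_{k\geq2}\frac1{\sqrt{1-a_k}}\,
\exp\Big(-\frac{a_kX_k^2}{2(1-a_k)}\Big).
\]

\end{document}
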